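\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Af}{\mathbb A}
\newcommand{\Ol}{\mathcal O}
\newcommand{\MM}{\mathbf M}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\loc}{Locus}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}
\title{\uppercase{The Lefschetz defect of subvarieties of Fano manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

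\begin{abstract}
We prove that, on a Fano manifold $X$ of pseudoindex $\iota\ge 2$, the curves of any subvariety of codimension $c$ span a subspace of codimension at most $c/(\iota-1)$ in $N_1(X)$, and we determine when equality holds.
\end{abstract}

\section{Introduction}

Let $X$ be a {\it Fano manifold}, that is, a complex projective manifold with $-K_X$ ample. Its {\it pseudoindex} $\iota_X$ is the least value of $-K_X\cdot C$ on rational curves $C\subset X$. Write $N_1(X)$ for the real vector space of numerical classes of 1-cycles, and $\rho_X$ for its dimension. For a closed subset $Z\subset X$, let $N_1(Z,X)$ be the subspace spanned by the curves in $Z$. We call
$$\delta(Z)=\rho_X-\dim N_1(Z,X)$$
the {\it defect} of $Z$. It counts the independent divisor classes of $X$ which are numerically trivial on $Z$, so it measures the failure of the Lefschetz theorem for $Z$.

The defect is understood at the two ends of the range of dimensions. For a prime divisor $Z$, Casagrande \cite{Ca} proved that $\delta(Z)\le 8$. She also proved that if $\iota_X\ge2$ then $\delta(Z)=0$, unless $\iota_X=2$ and $X$ is a smooth $\PP^1$-fibration. These results started the theory of the Lefschetz defect; see \cite{Ca2} for its present state.

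For a point the defect is $\rho_X$. Bonavero, Casagrande, Debarre and Druel \cite{BCDD}, following Mukai and Wi\'sniewski \cite{Wi}, conjectured that $(\iota_X-1)\rho_X\le\dim X$, with equality only for $(\PP^{\iota_X-1})^{\rho_X}$. This was proved in dimension five in \cite{ACO}, and recently in every dimension in \cite{OAI}; see also \cite{Li}.

In between lies the problem of bounding $\delta(Z)$ in terms of the codimension of $Z$, independently of the dimension of $X$. The dimension estimates of \cite{BCDD,ACO} give such a bound when there are enough unsplit families of rational curves meeting one another suitably, but such families are not known to exist in general.

\medskip
Here we solve the problem, with the optimal bound, for all Fano manifolds of pseudoindex at least two. Nothing is assumed about the singularities or the normal bundle of $Z$, or about the contractions of $X$.

In Section \ref{base} we consider rational curves joining $Z$ to a very general point, and compactify their space by allowing base points. In Section \ref{ineq} we show that, if $\delta(Z)>0$, base points over $Z$ must occur in codimension one. This yields trees of rational curves attached to $Z$ which sweep out a large subvariety. The trees may break further, but only the breakings along divisors of that subvariety matter, and each of them costs one dimension. Section \ref{equal} treats the case of equality.

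\medskip
The precise statement is the following.

\begin{theorem}\label{main}
Let $X$ be a Fano manifold and let $Z\subset X$ be an irreducible closed subvariety of codimension $c$ and defect $\delta$.
\begin{enumerate}
\item[\rm(a)] There are rational curves $C_1,\dots,C_\delta\subset X$ whose classes form a basis of $N_1(X)/N_1(Z,X)$ and satisfy
$$\sum_{j=1}^{\delta}(-K_X\cdot C_j-1)\le c.$$
In particular $(\iota_X-1)\,\delta\le c$.
\item[\rm(b)] Assume $\iota_X\ge2$. Then $(\iota_X-1)\,\delta=c$ if and only if there is a smooth morphism $\pi:X\to Y$ onto a Fano manifold or a point, with all fibers isomorphic to $(\PP^{\iota_X-1})^{\delta}$, whose restriction to $Z$ is finite and surjective.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{image}
If a Fano manifold $X$ has a surjective morphism onto a projective variety $T$, then $(\iota_X-1)\,\rho_T\le\dim T$.
\end{corollary}

The cases $c=1$ and $c=\dim X$ give back Casagrande's theorem for $\iota_X\ge2$ and the theorem of \cite{OAI}; neither is used in the proof. When $\iota_X=1$, part (a) says that $N_1(X)$ is spanned by $N_1(Z,X)$, by rational curves of anticanonical degree one, and by at most $c$ further classes. We do not bound the defect itself in that case.

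The compactification by maps with base points is the space of quasimaps of Drinfeld and Givental \cite{Gi}. Relation (\ref{rel}) below is an elementary form of a divisor relation of Lee and Pandharipande \cite{LP}. The plan of enlarging a subvariety by loci of rational curves, while keeping track of numerical classes, is that of \cite{Wi,BCDD,ACO,Oc}.

\section{Preliminaries}

Throughout, $X$ is a Fano manifold of dimension $n$. The {\it degree} of a curve class, or of a map from a curve to $X$, is its intersection number with $-K_X$. The empty set has dimension $-\infty$.

\subsection{Free curves}

A morphism $h:\PP^1\to X$ is {\it free} if $h^*T_X$ is nef, and {\it very free} if $h^*T_X$ is ample. We count constant maps as free. We use the following facts from \cite{Ko}.

\begin{enumerate}
\item[(F1)] The free maps of degree $k$ form a smooth scheme of finite type and pure dimension $n+k$. Evaluation at a point of $\PP^1$ is a smooth morphism on it (II.3.5).
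\item[(F2)] The images of the nonfree maps of degree $k$ lie in a proper closed subset $X_k\subset X$ (II.3.10--3.11).
\item[(F3)] Any finite subset of $X$ lies on a very free rational curve (IV.3.9; $X$ is rationally connected by \cite{KMM}).
\item[(F4)] If sufficiently many free rational curves are attached at distinct points of a given rational curve, then some subcomb with at least one tooth can be smoothed (II.7.9).
\end{enumerate}

\begin{lemma}\label{through}
Let $x,y\in X$ be distinct points and let $V\subsetneq N_1(X)$ be a subspace. There is a morphism $f:\PP^1\to X$ with $f(\infty)=x$ and $f(0)=y$ whose class is not in $V$.
\end{lemma}

\begin{proof}
By the Cone Theorem some rational curve $C$ has class outside $V$. Fix a point $o\notin\bigcup_kX_k$. By (F3) we can attach to $C$ many free curves through $o$, and by (F4) we can smooth a subcomb with at least one tooth. The general smoothing is free, since otherwise the subcomb, which passes through $o$, would lie in some $X_k$. Either this smoothing or one of the teeth is then a free curve $C'$ with class outside $V$.

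Choose $y'\in C'\setminus\{x,y\}$ and a very free curve $C''$ through $x,y,y'$. If its class is not in $V$ we are done. Otherwise glue $C'$ to $C''$ at $y'$. On the resulting nodal curve, the pullback of $T_X$ twisted by $-x-y$ has no $H^1$. So the curve can be smoothed with $x$ and $y$ fixed, and its class is not in $V$.
\end{proof}

\begin{lemma}\label{general}
Let $\mathcal Y$ be a countable set of irreducible closed subvarieties of $X$, and let $x\in X$ be very general. For every $Y\in\mathcal Y$ and every $k\ge0$, the morphisms $h:\PP^1\to X$ of degree $k$ with $h(\infty)=x$ and $h(0)\in Y$ form a set of dimension at most $k-\codim Y$. In particular $x\in Y$ only if $Y=X$.
\end{lemma}

\begin{proof}
By (F2) all these morphisms are free. By (F1) the free morphisms of degree $k$ with $h(0)\in Y$ form a scheme of dimension at most $n+k-\codim Y$. Now take a general fiber of the evaluation at $\infty$. The last assertion is the case $k=0$.
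\end{proof}

\subsection{Stable maps}

For $t\ge1$ let $\MM_t$ be the coarse moduli space of stable maps to $X$ of genus zero and degree $t$ with two marked points \cite{FP}. It is projective, because $-K_X$ is ample, and it has evaluation maps $\ev_1,\ev_2:\MM_t\to X$. By a {\it component} of a stable map we always mean an irreducible component of the source which is not contracted. A point of $\MM_t$ has at most $t$ components.

\begin{remark}\label{stable}
We need three standard properties.

(i) $\MM_t$ is a finite union of locally closed sets on which the number of components and their classes are constant. Under specialization each component breaks into one or more components, whose classes add up to its class. Thus the number of components is upper semicontinuous, and the classes do not change unless this number jumps.

(ii) For every irreducible closed $M\subset\MM_t$ there is a family of stable maps over a smooth projective variety which maps onto $M$. Indeed the moduli stack has a finite cover by a scheme \cite[Proposition 2.6]{Vi}, and we can resolve singularities.

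(iii) A nonzero connected effective 1-cycle with rational components, together with two points of its support, is the image of a two-pointed stable map of genus zero. To see this, take as many copies of the normalization of each curve as its multiplicity and glue them into a tree, inserting contracted curves where special points coincide.
\end{remark}

\begin{definition}
Let $Z\subset X$ be closed and let $V\subset N_1(X)$ be a subspace. We denote by $\MM_t(Z,V)\subset\MM_t$ the set of stable maps which send the first marked point into $Z$ and have a component with class outside $V$. It is closed by Remark \ref{stable} (i). For an irreducible closed $M\subset\MM_t$, we denote by $r(M)$ the number of components of its general member.
\end{definition}

\subsection{Unsplit families and projective bundles}

This subsection is used only in Section \ref{equal}. A {\it family} is an irreducible component $H$ of the normalized space of rational curves on $X$. It is {\it unsplit} if it is proper, which is always the case in degree $\iota_X$. We write $\loc(H)_Z$ for the union of the curves of $H$ which meet $Z$.

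\begin{proposition}\label{unsplit}
Let $H$ be an unsplit family of class $\gamma$, and let $Z$ be an irreducible closed subvariety which meets a curve of $H$.
\begin{enumerate}
\item[\rm(a)] {\rm\cite[Lemma 1]{Oc}} $N_1(\loc(H)_Z,X)\subset N_1(Z,X)+\RR\gamma$.
\item[\rm(b)] {\rm\cite[Lemma 5.4]{ACO}} If $\gamma\notin N_1(Z,X)$, then $\dim\loc(H)_Z\ge\dim Z+\deg\gamma-1$.
\item[\rm(c)] {\rm\cite[IV.4.16, IV.3.13.3]{Ko}} If $H$ covers $X$, then a dense open subset of $X$ has a proper morphism whose fibers $F$ are equivalence classes for connection by chains of curves of $H$. They satisfy $N_1(F,X)=\RR\gamma$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{proj}
{\rm(a) \cite{CMS}} A Fano manifold of dimension $m$ and pseudoindex at least $m+1$ is $\PP^m$.

{\rm(b) \cite[Theorem 1.3]{HN}} Let $\pi$ be an elementary Mori contraction of fiber type of a projective manifold. If all its fibers have dimension $m$, and all contracted rational curves have anticanonical degree at least $m+1$, then $\pi$ is smooth with fibers $\PP^m$.
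\end{proposition}

\begin{remark}\label{section}
Let $\pi:X\to X'$ be smooth with fibers $\PP^m$ and $\dim X'>0$. Then $X'$ is Fano \cite[Corollary 2.9]{KMM}. Over the normalization of a rational curve $C\subset X'$, the fibration is the projectivization of a bundle $\bigoplus\Ol(a_j)$ with $0=a_0\le\dots\le a_m$. The section given by the quotient $\Ol(a_0)$ has degree $-K_{X'}\cdot C-\sum a_j$ in $X$, so
\begin{equation}\label{sec}
-K_{X'}\cdot C-\sum a_j\ge\iota_X .
\end{equation}
In particular $\iota_{X'}\ge\iota_X$, as observed in \cite{BCDD}.
\end{remark}

\section{Curves with base points}\label{base}

{\bf Setup.}\quad In this section and the next, $Z\subset X$ is an irreducible closed subvariety of codimension $c$, and $V\subsetneq N_1(X)$ is a subspace spanned by classes of curves and containing $N_1(Z,X)$. In particular $Z\ne X$.

\medskip
Fix $x\in X$, an embedding $X\subset\PP^N$ with $x=[1:0:\dots:0]$, and an integer $e\ge1$. Let $\Af$ be the affine space of tuples $f=(f_0,\dots,f_N)$ of polynomials
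$$f_0=z^e+\sum_{k=1}^e a_{0k}z^{e-k},\qquad f_j=\sum_{k=1}^e a_{jk}z^{e-k}\quad(1\le j\le N).$$
The group $\CC^*$ acts on $\Af$ by $f(z)\mapsto\lambda^ef(z/\lambda)$, and the coordinate $a_{jk}$ has weight $k>0$. The tuples without common roots correspond bijectively to the morphisms $\PP^1\to\PP^N$ which send $\infty$ to $x$ and pull $\Ol(1)$ back to $\Ol(e)$.

Every $f\in\Af$ can be written uniquely as $f=gh$, where $g$ is a monic polynomial and $h$ is a tuple without common roots. We regard $h$ as a morphism $\PP^1\to\PP^N$, possibly constant, with $h(\infty)=x$. We denote by $s(g)$ the number of distinct {\it nonzero} roots of $g$.

\begin{definition}
For an irreducible closed $Y\subset X$ and an integer $k$, let $B(Y,k)\subset\Af$ be the closure of the set of tuples $gh$ such that
$$h(\PP^1)\subset X,\qquad h(0)\in Y,\qquad \deg h+s(g)\le k.$$
As always, $\deg h$ is the anticanonical degree. The set $B(Y,k)$ is $\CC^*$-invariant.
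\end{definition}

\begin{lemma}\label{count}
If $x$ and $\mathcal Y$ are as in Lemma \ref{general} and $Y\in\mathcal Y$, then $\dim B(Y,k)\le k-\codim Y$.
\end{lemma}

\begin{proof}
There are finitely many choices for $\deg h$ and for the multiplicities of the roots of $g$. For each choice, $g$ depends on $s(g)$ parameters, and $h$ on at most $\deg h-\codim Y$.
\end{proof}

\begin{lemma}\label{break}
Let $W^\circ\subset\Af$ be an irreducible, locally closed, $\CC^*$-invariant set of morphisms $f:\PP^1\to X$ of class $\beta\notin V$ with $f(0)\in Z$. Let $W$ be its closure, and assume $\dim W\ge2$. Let $B\subset\Af$ be a closed invariant set with $\dim B\le\dim W-2$.

Then there are an integer $t$ with $1\le t\le\deg\beta$ and an irreducible component $M$ of $\MM_t(Z,V)$ such that $B(\ev_2(M),\deg\beta-t)$ is not contained in $B$.
\end{lemma}

\begin{proof}
{\bf Step 1.}\quad A ruled surface.

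Let $u:\Af'\to\Af$ be the finite map of affine spaces given by $a_{jk}=y_{jk}^{\,k}$. It is equivariant for the scalar action on $\Af'$. Choose an irreducible component $W'$ of $u^{-1}(W)$ which maps onto $W$. It is a cone of dimension at least two, and $W'\cap u^{-1}(B)$ has codimension at least two in it. Taking general hyperplane sections, we find a complete irreducible curve in $\PP(W')$ which misses $\PP(u^{-1}(B))$ and whose general point lies over $W^\circ$.

Let $\Gamma$ be its normalization, let $L$ be the pullback of $\Ol(1)$, and put $w=\deg_\Gamma L>0$. The $a_{jk}$ become sections of $L^k$. Let $S\to\Gamma$ be the ruled surface obtained by adding a section $\Sigma_\infty$ to the total space of $L$. Denote by $\Sigma_0$ the zero section and by $F$ a fiber, so that
$$\Sigma_0\equiv\Sigma_\infty+wF.$$
Taking for $z$ the tautological coordinate of $L$, the polynomials $f_j$ define a rational map $\varphi:S\dashrightarrow X$. It is regular along $\Sigma_\infty$ and contracts this section to $x$. It sends the general point of $\Sigma_0$ into $Z$, and it has class $\beta$ on the general fiber.

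The $f_j$ have no common zero on the general fiber, and $f_0$ does not vanish identically on any fiber. So their common zeros are finite in number. As $S$ is smooth, they are exactly the points of indeterminacy of $\varphi$. Let $\nu:\widetilde S\to S$ be a sequence of blow-ups over these points such that $\psi=\varphi\circ\nu$ is a morphism.

\medskip
{\bf Step 2.}\quad A base point on the zero section.

Write $\nu^*\Sigma_0=\widetilde\Sigma_0+\sum m_lE_l$, where $\widetilde\Sigma_0$ is the strict transform and the $E_l$ are the exceptional curves over points of $\Sigma_0$. Pulling back the relation above and pushing it forward to $X$, we obtain
\begin{equation}\label{rel}
w\beta=[\psi_*\widetilde\Sigma_0]+\sum m_l\,[\psi_*E_l].
\end{equation}
The first term on the right is in $V$, because $\psi(\widetilde\Sigma_0)\subset Z$. Since $\beta\notin V$, some $[\psi_*E_l]$ is not in $V$. Let $b\in\Gamma$ be the point over which this $E_l$ lies. Trivializing $L$ at $b$, we get a tuple $gh\in W\setminus B$ with $g(0)=0$.

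\medskip
{\bf Step 3.}\quad The fiber over $b$.

On the strict transform of the fiber $F_b$ the map $\psi$ is $h$; in particular $h(\PP^1)\subset X$. For each root $a$ of $g$, let $T_a$ be the pushforward to $X$ of the exceptional part of $\nu^*F_b$ over the point $a\in F_b$. It is a connected effective cycle with rational components. It is nonzero, because $\varphi$ is not regular at that point. Hence, with $t=\deg T_0\ge1$,
$$\deg\beta=\deg h+t+\sum_{a\ne0}\deg T_a\ge\deg h+t+s(g).$$
The support of $T_0$ contains $h(0)$, a point of $\psi(\widetilde\Sigma_0)\subset Z$, and the curve $\psi(E_l)$. By Remark \ref{stable} (iii), $h(0)\in\ev_2(M)$ for some irreducible component $M$ of $\MM_t(Z,V)$. Thus $gh$ lies in $B(\ev_2(M),\deg\beta-t)$ and not in $B$.
\end{proof}

\section{The inequality}\label{ineq}

\subsection{A large family of trees}

\begin{proposition}\label{large}
There are an integer $t\ge1$ and an irreducible component $M$ of $\MM_t(Z,V)$ with $\dim\ev_2(M)\ge\dim Z+t-1$.
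\end{proposition}

\begin{proof}
Suppose not, so that
\begin{equation}\label{small}
\codim\ev_2(M)\ge c-t+2
\end{equation}
for every $t$ and every irreducible component $M$ of $\MM_t(Z,V)$. Let $\mathcal Y$ be the countable set of all the subvarieties $\ev_2(M)$, and choose $x\notin Z$ as in Lemma \ref{general}.

By Lemma \ref{through} there is a morphism $f:\PP^1\to X$ of class $\beta\notin V$ with $f(\infty)=x$ and $f(0)\in Z$. Put $d=\deg\beta$. With the marked points $0$ and $\infty$, the map $f$ lies in a component $M$ of $\MM_d(Z,V)$. Since $x\in\ev_2(M)$ we have $\ev_2(M)=X$, and (\ref{small}) gives $d-c\ge2$.

Form the space $\Af$ of Section \ref{base} with $e=\Ol_{\PP^N}(1)\cdot\beta$. The morphisms to $X$ of class $\beta$ which send $\infty$ to $x$ are free, so by (F1) they form a locally closed subset of $\Af$ of pure dimension $d$. Let $W^\circ$ be an irreducible component of the nonempty subset of those which send $0$ into $Z$. It is $\CC^*$-invariant. Since $X$ is smooth,
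$$\dim W^\circ\ge d-c\ge2.$$

Let $B$ be the union of the finitely many sets $B(\ev_2(M),d-t)$, for $1\le t\le d$ and $M$ a component of $\MM_t(Z,V)$. By Lemma \ref{count} and (\ref{small}), each of them has dimension at most
$$(d-t)-(c-t+2)=d-c-2\le\dim W^\circ-2.$$
This contradicts Lemma \ref{break}.
\end{proof}

\subsection{The classes on the new subvariety}

\begin{proposition}\label{step}
There are an irreducible closed subvariety $Z'\subset X$ and a stable map meeting $Z$, with components of classes $\gamma_1,\dots,\gamma_r$, such that
\begin{enumerate}
\item[\rm(i)] $V':=V+\RR\gamma_1+\dots+\RR\gamma_r$ is strictly larger than $V$;
\item[\rm(ii)] $\codim Z'\le c-\sum_{j=1}^r(\deg\gamma_j-1)$;
\item[\rm(iii)] $N_1(Z',X)\subset V'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $t$ as in Proposition \ref{large}. By that proposition there are irreducible closed subsets $M\subset\MM_t(Z,V)$ with
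\begin{equation}\label{good}
\dim\ev_2(M)\ge\dim Z+t-r(M).
\end{equation}
Since $r(M)\le t$, we can choose one for which $r=r(M)$ is maximal. Put $Z'=\ev_2(M)$, and let $\gamma_1,\dots,\gamma_r$ be the classes of the components of the general member of $M$. Then (i) holds by the definition of $\MM_t(Z,V)$. As $\sum\deg\gamma_j=t$, (ii) is (\ref{good}).

To prove (iii) we may assume $\dim Z'>0$. By Remark \ref{stable} (ii) there is a family of stable maps over a smooth projective variety $R$ mapping onto $M$. Let $p:R\to Z$ and $q:R\to Z'$ be the two evaluations. Cutting $R$ by general very ample divisors, we arrange that $q$ is generically finite and surjective, and that the general member still has components of classes $\gamma_1,\dots,\gamma_r$. Let $U\subset R$ be the dense open set of members with exactly $r$ components. By Remark \ref{stable} (i), the components of every member of $U$ have these same classes.

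\medskip
{\bf Claim.}\quad {\it If $G\subset R\setminus U$ is a prime divisor, then $q(G)$ has codimension at least two in $Z'$.}

\medskip
Otherwise, let $M'\subset M$ be the image of $G$. Then $r(M')\ge r+1$ and
$$\dim\ev_2(M')=\dim Z'-1\ge\dim Z+t-r(M').$$
This contradicts the maximality of $r$, and proves the claim.

\medskip
Now let $D$ be a Cartier divisor on $X$ which vanishes on $V'$. Its pullback to the universal curve over $U$ has degree zero on every irreducible component of every fiber. The fibers are trees of smooth rational curves, so this line bundle is pulled back from $U$. Restricting it to the two sections, we see that $p^*\Ol(D)$ and $q^*\Ol(D)$ are isomorphic on $U$. Hence
$$q^*\Ol(D)\simeq p^*\Ol(D)\otimes\Ol_R(\Delta)$$
for a divisor $\Delta$ supported on $R\setminus U$. Since $N_1(Z,X)\subset V'$, we have $p^*D\equiv0$, and so $\Delta\equiv q^*D$.

Let $R\to R_0\to Z'$ be the Stein factorization of $q$. The first map is birational and $R_0$ is normal. The divisor $\Delta$ is numerically trivial over $R_0$, and it is exceptional over $R_0$ by the claim. The negativity lemma \cite[Lemma 3.39]{KM}, applied to $\Delta$ and to $-\Delta$, gives $\Delta=0$. Therefore $q^*D\equiv0$, and $D$ vanishes on $N_1(Z',X)$. Being a rational subspace, $V'$ is cut out by such divisors $D$, and (iii) follows.
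\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\rm(a)}]
Start with $Z$ and $V=N_1(Z,X)$. As long as $V\ne N_1(X)$, replace $(Z,V)$ by the pair $(Z',V')$ of Proposition \ref{step}. This can be repeated by (iii), and it stops by (i).

The classes $\gamma_j$ found in all the steps span $N_1(X)$ modulo the original $N_1(Z,X)$. Codimensions are nonnegative, so by (ii) the sum of all the numbers $\deg\gamma_j-1$ is at most $c$. Each $\gamma_j$ is a positive integral multiple of the class of a rational curve, and each term of the sum is nonnegative. We may therefore replace the $\gamma_j$ by these curves and extract a basis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{image}]
Let $Z$ be an irreducible component of a fiber. Then $\codim Z\le\dim T$. The surjection $N_1(X)\to N_1(T)$ kills $N_1(Z,X)$, so $\delta(Z)\ge\rho_T$.
\end{proof}

\section{The case of equality}\label{equal}

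{\bf Setup.}\quad In this section $\iota=\iota_X\ge2$. We call an irreducible closed subvariety $Z$ {\it tight} if $\codim Z=(\iota-1)\,\delta(Z)$.

\begin{lemma}\label{tight}
Let $Z$ be tight, with $\delta=\delta(Z)>0$. There are an unsplit family $H$ of degree $\iota$ and class $\gamma\notin N_1(Z,X)$, and a tight subvariety $Z_1\subset\loc(H)_Z$, with $N_1(Z_1,X)=N_1(Z,X)\oplus\RR\gamma$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{step} with $V=N_1(Z,X)$, and put $k=\dim V'/V\le r$. Then $\delta(Z')\ge\delta-k$, so Theorem \ref{main} (a) for $Z'$ gives
$$(\iota-1)(\delta-k)\le\codim Z'\le(\iota-1)\delta-\sum_{j=1}^r(\deg\gamma_j-1)\le(\iota-1)(\delta-r).$$
Hence $k=r$, so that no $\gamma_j$ lies in $V$, and every $\gamma_j$ has degree $\iota$. One of the components of the stable map meets $Z$. Let $\gamma$ be its class and let $H$ be a family containing it.

By Proposition \ref{unsplit}, some irreducible component $Z_1$ of $\loc(H)_Z$ satisfies
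$$\codim Z_1\le(\iota-1)(\delta-1),\qquad N_1(Z_1,X)\subset V\oplus\RR\gamma.$$
By Theorem \ref{main} (a) both relations are equalities.
\end{proof}

\begin{proposition}\label{one}
Let $T$ be tight, with $\delta(T)=1$. Then $X$ has a smooth elementary contraction with fibers $\PP^{\iota-1}$ whose ray is not contained in $N_1(T,X)$.
\end{proposition}

\begin{proof}
Take $H$ and $\gamma$ as in Lemma \ref{tight}. The only tight subvariety of defect zero is $X$, so $\loc(H)_T=X$. Since $T$ has codimension $\iota-1$ in the smooth variety $X$, and $\gamma\notin N_1(T,X)$, we have:

\medskip
$(*)$\quad if an irreducible closed subvariety $\Lambda$ meets $T$ and $N_1(\Lambda,X)\subset\RR\gamma$, then $\Lambda\cap T$ is finite, and so $\dim\Lambda\le\iota-1$.

\medskip
Let $F$ be a general fiber of the fibration of Proposition \ref{unsplit} (c). It is smooth and connected, and it meets $T$ because $\loc(H)_T=X$. So $\dim F\le\iota-1$ by $(*)$. The opposite inequality is Proposition \ref{unsplit} (b) for a point of $F$. Since $K_F=K_X|_F$, Proposition \ref{proj} (a) gives $F\simeq\PP^{\iota-1}$, and the lines of $F$ have class $\gamma$.

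Let $X'$ be the normalization of the closure, in the Chow variety of $X$, of the family of general fibers. Let $\mathcal U\subset X'\times X$ be the support of the universal cycle. It is irreducible and maps birationally onto $X$. Its fibers $F_y$, for $y\in X'$, have pure dimension $\iota-1$ and meet $T$.

Two points of $F_y$ are limits of pairs of points on general fibers. So they are joined in $F_y$ by a limit of lines. This limit is a cycle of degree $\iota$ with rational components, hence an irreducible rational curve of class $\gamma$. It follows that every $F_y$ is irreducible.

Suppose that $\mathcal U\to X$ is not finite. Then there are a point $x\in X$ and a complete irreducible curve $A\subset X'$ with $x\in F_y$ for all $y\in A$. The union $\Lambda$ of these $F_y$ is irreducible of dimension $\iota$, and it meets $T$. It is covered by rational curves of class $\gamma$ through $x$, and these belong to finitely many unsplit families. So $N_1(\Lambda,X)=\RR\gamma$ by Proposition \ref{unsplit} (a), which contradicts $(*)$.

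Thus $\mathcal U\to X$ is finite and birational, hence an isomorphism. We obtain a morphism $X\to X'$ with connected fibers of dimension $\iota-1$, which contracts exactly the ray of $\gamma$. It is smooth with fibers $\PP^{\iota-1}$ by Proposition \ref{proj} (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\rm(b)}]
If $\pi$ exists, then $c=\dim X-\dim Y=(\iota-1)\delta$. Conversely, let $Z$ be tight. We argue by induction on $\delta$. If $\delta=0$, then $Z=X$ and we take the identity.

Let $\delta>0$. Applying Lemma \ref{tight} $\delta-1$ times, we find a tight subvariety $T$ of defect one with $N_1(Z,X)\subset N_1(T,X)$. Let $\pi_1:X\to X'$ be the contraction given by Proposition \ref{one}. Its ray is not in $N_1(Z,X)$, so $\pi_1$ is finite on $Z$. The image $\pi_1(Z)$ has codimension $(\iota-1)(\delta-1)$ and defect $\delta-1$ in $X'$. If $\delta=1$ we are done.

If $\delta>1$, then $X'$ is Fano with $\iota_{X'}\ge\iota$ by Remark \ref{section}, and part (a) for $\pi_1(Z)$ gives $\iota_{X'}=\iota$. By induction there is a smooth morphism $\pi_2:X'\to Y$ with fibers $P=(\PP^{\iota-1})^{\delta-1}$ which is finite and surjective on $\pi_1(Z)$. Then $\pi=\pi_2\circ\pi_1$ is smooth, and it is finite and surjective on $Z$.

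It remains to identify the fibers of $\pi$. Since the Brauer group of $P$ is trivial, each of them is the projectivization of a vector bundle $\mathcal E$ of rank $\iota$ on $P$. A line in a factor of $P$ has anticanonical degree $\iota$ in $X'$. By (\ref{sec}), all the summands of $\mathcal E$ on such a line have the same degree. After a twist, $\mathcal E$ is trivial on all these lines. A bundle on projective space which is trivial on every line is trivial \cite[Theorem I.3.2.1]{OSS}. So $\mathcal E$ descends along the projection forgetting one factor of $P$, and repeating this shows that it is trivial. The fiber is therefore $(\PP^{\iota-1})^\delta$.
\end{proof}

\begin{example}
The bound is attained for all $\iota\ge2$ and all $\delta\ge1$, in arbitrarily large dimension: take $X=Y\times(\PP^{\iota-1})^\delta$ with $\iota_Y\ge\iota$, and $Z=Y\times\{\mathrm{point}\}$.

The fibration need not be a product. Let $X$ be the blow-up of $\PP^n$ along a linear $\PP^k$, with $n\ge2k+3$, so that $\iota_X=k+2$. A nontrivial fiber $Z$ of the blow-up has codimension $k+1$ and defect one. It is a section of the nontrivial $\PP^{k+1}$-bundle $X\to\PP^{n-k-1}$.
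\end{example}

\end{document}
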